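\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\title{The Lyubarskii--Seip--Wallst\'en Theorem for Quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a regular model set in $\RR^{2n}$ has no resonant complex subspace, then
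the Gaussian Gabor system over it is a frame exactly when its density is
greater than one, and a Riesz sequence exactly when its density is less than
one.  The underlying sampling and interpolation theorems in the Fock space
hold with multiplicities, and the condition on subspaces characterizes the
Euclidean cut and project schemes for which they hold.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A stable expansion in time-frequency shifts needs at least one function per
unit volume of phase space.  For Gaussians on the line nothing more is
needed.  This is the theorem of Lyubarskii, Seip and Wallst\'en
\cite{Lyubarskii,Seip,SW}: the shifts of a Gaussian along a separated set
$\Lambda\subseteq\RR^2$ form a frame if and only if the lower Beurling density
of $\Lambda$ is greater than one.  In higher dimensions the statement fails
already for products of planar lattices, and finding the sets to which it
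extends is a long-standing problem (see \cite{GL,LW}).  We solve this problem
for Meyer's quasicrystals, in every dimension.

Let $n,m\ge1$, and let $\Gamma$ be a lattice in $\RR^{2n}\times\RR^m$, with
elements $\gamma=(\gamma_1,\gamma_2)$.  We assume throughout that $\Gamma$
defines a {\em cut and project scheme}, i.e.\ that $\gamma\mapsto\gamma_1$ is
injective and $\gamma\mapsto\gamma_2$ has dense image.  For
$W\subseteq\RR^m$, put
\begin{equation*}
\Lambda(W)=\{\gamma_1 : \gamma\in\Gamma,\ \gamma_2\in W\},
\end{equation*}
and for measurable $W$ put $D(W)=\abs{W}/\mathrm{covol}(\Gamma)$.  If $W$ is
bounded, has nonempty interior, and $\abs{\partial W}=0$, then $\Lambda(W)$ is
called a {\em regular model set}.  It has uniform density $D(W)$.  A subspace
of $\RR^{2n}\times\RR^m$ is {\em rational} if it is spanned by elements of
$\Gamma$.  We call a subspace $E$ of $\RR^{2n}$ {\em resonant} if
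$0\ne E\ne\RR^{2n}$ and $E\times U$ is rational for some subspace $U$ of
$\RR^m$.

If $\Omega$ is a symmetric complex $n\times n$ matrix with positive definite
imaginary part, let $g_\Omega(t)=e^{\pi i t\cdot\Omega t}$, and give
$\RR^{2n}$ the complex structure defined by the coordinate $\xi-\Omega x$.
The {\em Gabor system} of $g\in L^2(\RR^n)$ over $\Lambda$ is
\begin{equation*}
\G(g,\Lambda)=\{e^{2\pi i\xi\cdot t}g(t-x) : (x,\xi)\in\Lambda\}.
\end{equation*}

\begin{thm}\label{T:gabor}
Let $\Lambda(W)$ be a regular model set, and suppose that no resonant
subspace is complex.  Then $\G(g_\Omega,\Lambda(W))$ is a frame for
$L^2(\RR^n)$ if and only if $D(W)>1$, and it is a Riesz sequence if and only
if $D(W)<1$.
\end{thm}

For {\em every} $\Gamma$, the hypothesis holds for almost every $\Omega$.
Indeed, there are only countably many resonant subspaces, and each of them is
complex only for $\Omega$ in a real analytic set.  This set is proper, because
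the complex structures in question form a conjugacy class in the simple Lie
algebra $\mathfrak{sp}(2n,\RR)$, so span it, and this algebra acts
irreducibly.

For many $\Gamma$ the hypothesis holds for all $\Omega$.  If $m=1$, the map
$\gamma\mapsto\gamma_2$ is injective, and $\gamma\mapsto\gamma_1$ has dense
image, then there are no resonant subspaces at all: the first condition
excludes $U=0$ and the second excludes $U=\RR$.  For example, let $\tau\in\RR$
be transcendental, let $v=(\tau,\tau^2,\dots,\tau^{2n})$, and let $\Gamma$
consist of the points $(k+(k\cdot v+l)v,\ k\cdot v+l)$ with
$(k,l)\in\ZZ^{2n}\times\ZZ$.  Both projections are injective.  The first has
dense image because the equation $k\cdot v=l(1+\abs{v}^2)$ has no nonzero
integer solution.  The window $[0,1)$ gives
\begin{equation*}
\Lambda=\{k+\{k\cdot v\}\,v : k\in\ZZ^{2n}\},
\end{equation*}
where $\{k\cdot v\}$ is the fractional part.  Thus, for every Gaussian $g$ and
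every invertible matrix $M$, the system $\G(g,M\Lambda)$ is a frame if and
only if $\abs{\det M}<1$.

Theorem \ref{T:gabor} is a statement about entire functions.  For $\alpha>0$,
the {\em Fock space} $\F_\alpha$ consists of the entire functions on $\CC^n$
with
\begin{equation*}
\norm{F}^2=\alpha^n\int_{\CC^n}\abs{F(z)}^2e^{-\pi\alpha\abs{z}^2}\,dz<\infty.
\end{equation*}
The operators
\begin{equation*}
(T_aF)(z)=(T^\alpha_aF)(z)=e^{\pi\alpha(z\cdot\bar a-\abs{a}^2/2)}F(z-a),
\qquad a\in\CC^n,
\end{equation*}
are unitary on $\F_\alpha$.  Fix $s\ge1$, and let $A$ be the algebra of power
series at $0$ modulo terms of degree at least $s$.  We identify $A$ with the
space of polynomials of degree less than $s$, and give it any norm.  Let
$j_aF=j_a^\alpha F\in A$ be the class of $T_{-a}F$.  If $\Lambda$ is a
separated set and $I$ is an ideal of $A$, we say that $(\Lambda,I)$ is
{\em sampling} for $\F_\alpha$ if
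\begin{equation*}
\norm{F}^2\asymp\sum_{\lambda\in\Lambda}\dist(j_\lambda F,I)^2,
\qquad F\in\F_\alpha,
\end{equation*}
and {\em interpolating} if for every $c\in\ell^2(\Lambda,A)$ there is
$F\in\F_\alpha$ with $j_\lambda F-c_\lambda\in I$ for all
$\lambda\in\Lambda$.  The maximal ideal gives the usual notions.  From now on,
$\Gamma$ is a lattice in $\CC^n\times\RR^m$.

\begin{thm}\label{T:fock}
The following are equivalent.
\begin{enumerate}
\item[(a)] No complex subspace of $\CC^n$ is resonant.
\item[(b)] For every $\alpha>0$, every ideal $I$ of codimension $q\ge1$, and
every bounded $W\subseteq\RR^m$, the pair $(\Lambda(W),I)$ is sampling for
$\F_\alpha$ if $qD(W^\circ)>\alpha^n$, and interpolating for $\F_\alpha$ if
$qD(\overline W)<\alpha^n$.
\end{enumerate}
\end{thm}

A symplectic change of variables reduces Theorem \ref{T:gabor} to the standard
Gaussian.  The Bargmann transform then takes the Gaussian to a constant, and
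the shift by $(x,\xi)$ to a unimodular multiple of $T^1_{x-i\xi}$ (see
\cite{Grochenig}).  So the two density conditions in Theorem \ref{T:gabor} are
sufficient by Theorem \ref{T:fock}.  That they are necessary, with strict
inequalities, is known for arbitrary sets \cite{AFK,GOR}.  The Bargmann
transform also takes the Hermite functions $h_k$ to multiples of the
monomials.  Hence, if (a) holds, $\Lambda(W)$ is regular, and $K$ is a set of
$q$ multi-indices which is closed under decreasing the entries, then
$\bigcup_{k\in K}\G(h_k,\Lambda(W))$ is a frame when $qD(W)>1$ and a Riesz
sequence when $qD(W)<1$.  For $n=1$ this is due to Brekke and Seip \cite{BS}.

For $n\ge2$, Gr\"ochenig and Lyubarskii \cite{GL} treated certain complex
lattices.  Luef and Wang \cite{LW} obtained frames over almost every lattice,
but of density greater than $n^n/n!$, which grows exponentially with $n$; see
\cite{LTW} for Hermite functions.  Sampling and interpolating sets of nearly
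critical density, adapted to a given weight, are constructed from Fekete
points in \cite{GHOR}.  Gabor frames over quasicrystals were studied by
Kreisel \cite{Kreisel} and Matusiak \cite{Matusiak}.  The closest result is
that of Matei and Meyer \cite{MM}, who showed that density governs the
sampling of band-limited functions on model sets whose window is an interval.
They use the Poisson summation formula to pass to a problem in one variable.
We work directly in $\CC^n$, and show that a single nonzero function vanishing
on a model set produces, through its translates, enough functions to
interpolate on a slightly smaller one.  The window has to move continuously,
so the argument says nothing about lattices, which correspond to $m=0$.

\section{Multipliers of small growth}\label{S:multipliers}

We write $B_r$ for the closed ball of radius $r$ about the origin, in
whichever space is at hand.  The set $\Lambda(W)$ is separated if $W$ is
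bounded, and relatively dense if $W$ has an interior point.  Let
$\underline d(\Lambda)$ and $\overline d(\Lambda)$ be the lower and upper
limits of $\#(\Lambda\cap B_R)/\abs{B_R}$ as $R\to\infty$.  The density
formula for regular model sets \cite{Schlottmann} implies that for bounded $W$,
\begin{equation}\label{E:density}
D(W^\circ)\le\underline d(\Lambda(W))\le\overline d(\Lambda(W))
\le D(\overline W).
\end{equation}

The operators $T_a$ and $j_a$ make sense on all entire functions.  Note that
$T_{-a}=T_a^{-1}$, that $T_aT_b$ is a unimodular multiple of $T_{a+b}$, and
that
\begin{equation}\label{E:product}
j_a^{\alpha+\eps}(FG)=j_a^\alpha F\cdot j_a^\eps G.
\end{equation}
Since $j_a^\alpha F$ is the class of $F(a+\cdot)$ multiplied by a unit of $A$,
the ideal it generates does not depend on $\alpha$.  If $F\in\F_\alpha$, then
$\abs{F(z)}\le\norm{F}e^{\pi\alpha\abs{z}^2/2}$.  Conversely, an entire
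function with such a bound belongs to $\F_\beta$ for all $\beta>\alpha$.  By
the Cauchy estimates, if $\Lambda$ is separated then
\begin{equation}\label{E:bessel}
\sum_{\lambda\in\Lambda}\abs{j_\lambda F}^2\le C\norm{F}^2,
\qquad F\in\F_\alpha.
\end{equation}

The first two lemmas are standard in substance.  The first is a weak form of
the density theorem of Ramanathan and Steger \cite{RS}, proved by the method
of \cite{NO}.  The second is Beurling's argument with weak limits
\cite{Beurling}.

\begin{lem}\label{L:necessary}
Let $\Lambda\subseteq\CC^n$ be separated and let $I$ have codimension $q$.  If
$(\Lambda,I)$ is sampling for $\F_\alpha$, then
$q\,\underline d(\Lambda)\ge\alpha^n$.  If it is interpolating, then
$q\,\overline d(\Lambda)\le\alpha^n$.
\end{lem}

\begin{proof}
Let $P_1,\dots,P_q$ be a basis of the orthogonal complement of $I$ in
$A\subseteq\F_\alpha$.  The functions $\phi_{\lambda,i}=T_\lambda P_i$ form a
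frame in the first case and a Riesz sequence in the second.  Let
$\psi_{\lambda,i}$ be the canonical dual system, let $\Pi$ be the projection
onto the closed span, and put $k_z=T_z1$.  Then
\begin{equation*}
\begin{aligned}
\norm{\Pi k_z}^2
&=\sum_{\lambda,i}\ip{\phi_{\lambda,i},k_z}\ip{k_z,\psi_{\lambda,i}},\\
\ip{\phi_{\lambda,i},\psi_{\lambda,i}}
&=\alpha^n\int\ip{\phi_{\lambda,i},k_z}\ip{k_z,\psi_{\lambda,i}}\,dz,
\end{aligned}
\end{equation*}
and the product appearing on the right is $O(e^{-c\abs{z-\lambda}^2})$.
Therefore
\begin{equation*}
\alpha^n\int_{B_R}\norm{\Pi k_z}^2\,dz
=\sum_{\lambda\in\Lambda\cap B_R}\sum_{i=1}^q
\ip{\phi_{\lambda,i},\psi_{\lambda,i}}+O(R^{2n-1}).
\end{equation*}
For a frame, $\norm{\Pi k_z}=1$ and
$0\le\ip{\phi_{\lambda,i},\psi_{\lambda,i}}\le1$.  For a Riesz sequence,
$\norm{\Pi k_z}\le1$ and $\ip{\phi_{\lambda,i},\psi_{\lambda,i}}=1$.
\end{proof}

\begin{lem}\label{L:limits}
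Let $O\subseteq\RR^m$ be bounded, $\eta>0$ and $\alpha<\beta$.  If
$(\Lambda(O+B_\eta),I)$ is not sampling for $\F_\alpha$, then there is a
nonzero $F\in\F_\beta$ such that $j_\lambda F\in I$ for all
$\lambda\in\Lambda(O)$.
\end{lem}

\begin{proof}
Suppose there is no such $F$.  Put $\Lambda=\Lambda(O+B_\eta)$ and
$\eps=(\beta-\alpha)/2$.  We claim that
\begin{equation}\label{E:sup}
\sup_z\abs{H(z)}e^{-\pi(\alpha+\eps)\abs{z}^2/2}
\le C\sup_{\lambda\in\Lambda}\dist(j_\lambda^{\alpha+\eps}H,I)
\end{equation}
for all entire $H$ for which the left side is finite.  Otherwise there are
$H_\nu$ for which the left side is $1$ and the supremum on the right tends to
$0$.  Choose $a_\nu$ at which the weighted modulus of $H_\nu$ is at least
$1/2$, and $\lambda_\nu\in\Lambda(B_\eta)$ such that $a_\nu-\lambda_\nu$ is
bounded.  A subsequence of $T^{\alpha+\eps}_{-\lambda_\nu}H_\nu$ converges
locally uniformly to a nonzero $F\in\F_\beta$.  Since
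$\Lambda(O)+\lambda_\nu\subseteq\Lambda$, we have $j_\lambda F\in I$ for all
$\lambda\in\Lambda(O)$, contrary to our assumption.

Now let $F\in\F_\alpha$ and $a\in\CC^n$, and apply \eqref{E:sup} to
$H=F\cdot T_a^\eps1$.  Since $I$ is an ideal, \eqref{E:product} gives
\begin{equation*}
\abs{F(a)}^2e^{-\pi\alpha\abs{a}^2}
\le C\sum_{\lambda\in\Lambda}\dist(j_\lambda F,I)^2e^{-c\abs{a-\lambda}^2}.
\end{equation*}
Integrating in $a$ and using \eqref{E:bessel}, we find that $(\Lambda,I)$ is
sampling.
\end{proof}

In the rest of this section we assume that no complex subspace is resonant.
The next proposition is a zero estimate.  The device of comparing the
components of nested base loci is taken from transcendence theory
\cite{Philippon}; see also \cite{EKL}.  We use the basic theory of analytic
sets, including the theorems of Lelong and Wirtinger on their volume, as in
\cite{Chirka}.  We also use two facts about smooth plurisubharmonic functions,
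in which $\det u_{z\bar z}$ is the determinant of the complex Hessian.  The
comparison principle \cite{BT} says that if $u\ge\psi$ on the boundary of a
ball, then, within this ball,
\begin{equation}\label{E:comparison}
\int_{\{u<\psi\}}\det\psi_{z\bar z}\le\int_{\{u<\psi\}}\det u_{z\bar z}.
\end{equation}
The Chern--Levine--Nirenberg inequality \cite{CLN} says that in $\CC^n$,
\begin{equation}\label{E:CLN}
\int_{B_R}\det u_{z\bar z}\le C_n\Big(\sup_{B_{2R}}\abs{u}\Big)^n,
\end{equation}
where, by scaling, $C_n$ does not depend on $R$.

\begin{prop}\label{P:zero-estimate}
Let $\sigma,\eta>0$ and let $O$ be any subset of $\RR^m$.  For $i=0,1,2$, let
$\K_i$ be the space of functions in $\F_\sigma$ which vanish on
$\Lambda(O+B_{i\eta})$, and let $V_i$ be the set of their common zeros.  If
$\K_2\ne0$, then $V_0$ and $V_2$ have no common irreducible component of
positive dimension through the origin.
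\end{prop}

\begin{proof}
Suppose $Y$ is such a component.  Its dimension $k$ satisfies $1\le k<n$.  If
$(e_\nu)$ is an orthonormal basis of $\K_i$, put
\begin{equation*}
\kappa_i(z)=e^{-\pi\sigma\abs{z}^2}\sum_\nu\abs{e_\nu(z)}^2
=e^{-\pi\sigma\abs{z}^2}\sup\{\abs{F(z)}^2 : F\in\K_i,\ \norm{F}\le1\}.
\end{equation*}
Then $\kappa_i$ is smooth, $0\le\kappa_i\le1$, and its zero set is $V_i$.  For
$\lambda\in\Lambda(B_\eta)$, the operators $T_{\pm\lambda}$ map $\K_{i+1}$
into $\K_i$, so
\begin{equation}\label{E:sandwich}
V_0+\lambda\subseteq V_1\subseteq V_2+\lambda,
\qquad \kappa_1(z+\lambda)\ge\kappa_2(z).
\end{equation}
In particular, $Y+\lambda$ is an irreducible component of $V_1$.  Let
\begin{equation*}
\Delta=\{\gamma\in\Gamma : Y+\gamma_1=Y\},
\end{equation*}
let $S$ be the real span of $\Delta$, and let $\Delta_1$ and $E$ be the
projections of $\Delta$ and $S$ to $\CC^n$.  Then $\Delta_1\subseteq Y$, and
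$E$ lies within a bounded distance of $\Delta_1$.

{\em Step 1: $S=E\times U$ for some subspace $U$.}  Let $e\in E$.  For each
positive integer $\nu$, choose $\gamma^\nu\in\Gamma$ with
$\gamma^\nu_2\in B_\eta$, and $\delta^\nu\in\Delta_1$, so that
$\gamma_1^\nu-\nu e$ and $\delta^\nu-\nu e$ are bounded.  The component
$Y+\gamma_1^\nu$ of $V_1$ contains the point $\gamma_1^\nu-\delta^\nu$, which
stays in a compact set.  Only finitely many components of an analytic set meet
a compact set, so the $\gamma^\nu$ lie in finitely many cosets of $\Delta$.
Hence $(\nu e,0)$ stays within a bounded distance of $S$, and $(e,0)\in S$.
This proves the assertion.

{\em Step 2: $Y$ lies within a bounded distance of $E$.}  Otherwise there are
$y_1,y_2,\ldots\in Y$ with $\dist(y_i-y_{i'},E)>2$ for $i\ne i'$.  By Lelong's
theorem, the $2k$-dimensional volume of $Y\cap(y_i+B_1)$ is at least
$\pi^k/k!$.  By Wirtinger's theorem, this volume is the sum of the volumes,
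counted with multiplicity, of the projections to the coordinate $k$-planes.
After passing to a subsequence and permuting the coordinates, we may write
$z=(z',z'')\in\CC^k\times\CC^{n-k}$ and assume that the projection $p(z)=z'$
contributes at least $2c_0$ for every $i$, where $c_0>0$ depends only on $n$.

Let $Y^*$ be the set of points of $Y$ at which $V_2$ is a manifold, and thus
locally equal to $Y$, and at which $p|_Y$ is locally biholomorphic.  The rest
of $Y$ contributes nothing to the projected volume.  So there are compact sets
$Q_i\subseteq Y^*\cap(y_i+B_1)$ with
\begin{equation}\label{E:patch}
\int_{\CC^k}\#(Q_i\cap p^{-1}(z'))\,dz'\ge c_0.
\end{equation}
Let $L$ be a maximal subset of $\Lambda(B_\eta)$ whose points are at least $3$
apart.  Then $\underline d(L)>0$.  The sets $Q_i+\lambda$, for $i\ge1$ and
$\lambda\in L$, are pairwise disjoint.  Indeed, by \eqref{E:sandwich},
$Y+\lambda$ is the only component of $V_1$ through a point of $Q_i+\lambda$.
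If $Q_i+\lambda$ meets $Q_{i'}+\lambda'$, then
$\lambda-\lambda'\in\Delta_1\subseteq E$, so $i=i'$, and so
$\lambda=\lambda'$.

Fix a positive integer $l$, and let $Q=Q_1\cup\dots\cup Q_l$.  By compactness,
there are $r\in(0,1)$ and $b>0$ such that, for all $y\in Q$, the number
$\kappa_2(y+(0,\zeta))$ is positive when $0<\abs{\zeta}\le2r$, and is at least
$b$ when $\abs{\zeta}=r$.  By \eqref{E:sandwich}, the same is true of
$\kappa_1(x+(0,\zeta))$ for all $x\in Q+L$.  Since $\kappa_1$ vanishes on
$Q+L$, the $(n-k)$-dimensional balls
\begin{equation*}
X_x=\{x+(0,\zeta) : \abs{\zeta}<r\},\qquad x\in Q+L,
\end{equation*}
are pairwise disjoint.  The Schwarz lemma, applied to $T_{-x}F$ with
$F\in\K_1$, gives $\kappa_1(x+(0,\zeta))\le e^{\pi\sigma}\abs{\zeta}^2$ for
$\abs{\zeta}\le1$.

For $0<t<r$, the function
\begin{equation*}
u(z)=\log(t^2+\kappa_1(z))+\pi\sigma\abs{z}^2
=\log\Big(t^2e^{\pi\sigma\abs{z}^2}+\sum_\nu\abs{e_\nu(z)}^2\Big)
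\end{equation*}
is smooth and plurisubharmonic.  On $X_x$ it differs by an affine function
from
\begin{equation*}
u_x(\zeta)=\log\big(t^2+\kappa_1(x+(0,\zeta))\big)+\pi\sigma\abs{\zeta}^2.
\end{equation*}
Let $\psi(\zeta)=\frac12\log(t^2+\abs{\zeta}^2)+\log b-1$.  If
$\abs{\zeta}=r$, then $\psi<\log b\le u_x$.  If $\abs{\zeta}\le t$, then
$u_x\le2\log t+C$ and $\psi\ge\log t+\log b-1$.  Fix $t$ so small that
$u_x<\psi$ on $B_t$ for all $x\in Q+L$.  By \eqref{E:comparison},
\begin{equation*}
\int_{X_x}\det u_{z''\bar z''}\ge\int_{B_t}\det\psi_{\zeta\bar\zeta}=c_1,
\end{equation*}
where, by scaling, $c_1>0$ depends only on $n-k$.

Let $v=u+\abs{z}^2$.  Then $\det v_{z\bar z}$ is the sum of all the principal
minors of $u_{z\bar z}$, so it is at least $\det u_{z''\bar z''}$.  Integrate
first in $z''$ and then in $z'$.  By \eqref{E:patch} and \eqref{E:CLN}, for
all large $R$,
\begin{equation*}
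\begin{aligned}
c_0c_1l\cdot\#(L\cap B_R)
&\le\int_{B_{2R}}\det v_{z\bar z}\\
&\le C_n\big(16(\pi\sigma+1)R^2+2\abs{\log t}+1\big)^n.
\end{aligned}
\end{equation*}
When we divide by $R^{2n}$ and let $R\to\infty$, the parameter $t$ disappears.
This bounds $l$ in terms of $n$, $\sigma$ and $L$, which is absurd, as $l$ was
arbitrary.

{\em Step 3: conclusion.}  By Step 2, every point of $Y$ can be moved by
$\Delta_1$ into a fixed compact set.  If $\ell$ is a complex linear form whose
real part vanishes on $E$, then $\abs{e^\ell}$ therefore attains its maximum
on $Y$.  By the maximum principle, $\ell$ is constant on $Y$, hence zero
there.  It follows that $Y\subseteq E\cap iE$.  Since $\Delta_1\subseteq Y$
spans $E$, the subspace $E$ is complex, and it is nonzero because $k\ge1$.  It
is not resonant, so Step 1 forces $E=\CC^n$.  Since $\CC^n\times U$ is
rational, the image of $\Gamma$ in $\RR^m/U$ is discrete.  This image is also
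dense, so $U=\RR^m$, and $\Delta$ has rank $2n+m$.

Finally, consider the group
\begin{equation*}
\{a\in\CC^n : Y+a=Y\}=\bigcap_{y\in Y}(Y-y).
\end{equation*}
It is a proper analytic subset of $\CC^n$, so its identity component $E'$ is a
proper complex subspace.  It contains $\Delta_1$, which has rank greater than
$2n$, so $E'\ne0$.  The image of $\Delta$ in $\CC^n/E'$ is discrete, so
$\Delta\cap(E'\times\RR^m)$ has rank at least $\dim_\RR E'+m$.  Thus $E'$ is
resonant, a contradiction.
\end{proof}

\begin{cor}\label{C:uniqueness}
If $F\in\F_\sigma$ vanishes on $\Lambda(\RR^m)$, then $F=0$.
\end{cor}

\begin{proof}
Take $O=\RR^m$, so that $V_0=V_2$.  The group $\Lambda(\RR^m)$ has rank
$2n+m$, so it is not discrete, and $V_0$ has a component of positive dimension
through the origin.  Hence $\K_2=0$.
\end{proof}

We can now construct the multipliers.  The last part of the proof is
Bombieri's way of using H\"ormander's estimate \cite{Bombieri}.

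\begin{prop}\label{P:multiplier}
Let $N\subseteq\RR^m$ be a compact set of measure zero, and let $\eps>0$.
There are $\rho>0$ and $G\in\F_\eps$ such that $G(0)=1$ and $G$ vanishes on
$\Lambda(N+B_\rho)\setminus\{0\}$.
\end{prop}

\begin{proof}
We may assume that $0\in N$.  Choose $\sigma>0$ with $n\sigma<\eps$, and then
$\eta>0$ with $D(N+B_{(2n+1)\eta})<(\sigma/2)^n$.  By \eqref{E:density} and
Lemmas \ref{L:necessary} and \ref{L:limits}, some nonzero function in
$\F_\sigma$ vanishes on $\Lambda(N+B_{2n\eta})$.  For $1\le i\le n$, let $Z_i$
be the set of common zeros of the functions in $\F_\sigma$ which vanish on
$\Lambda(N+B_{2i\eta})$.  Then
\begin{equation*}
0\in Z_1\subseteq Z_2\subseteq\dots\subseteq Z_n\ne\CC^n.
\end{equation*}
If $\dim_0Z_1\ge1$, then the $n$ numbers $\dim_0Z_i$ lie between $1$ and
$n-1$, so two consecutive ones are equal.  The corresponding sets share a
component of that dimension through the origin, contrary to Proposition
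\ref{P:zero-estimate}.  Hence $0$ is an isolated point of $Z_1$.

Put $\rho=2\eta$.  By compactness, there are $F_1,\dots,F_l\in\F_\sigma$ which
vanish on $\Lambda(N+B_\rho)$ and have no common zero on some small sphere
about the origin.  Their common zeros inside the sphere form a compact
analytic set, which is finite.  So there is $\chi\in C_c^\infty(\CC^n)$, equal
to $1$ near $0$, whose support contains no other common zero.  Let
$\varphi=n\log\sum_i\abs{F_i}^2$.  This function is plurisubharmonic, so by
\cite[Theorem 4.4.2]{Hormander} there is a solution of
$\bar\partial f=\bar\partial\chi$ with
\begin{equation*}
\int\abs{f}^2e^{-\varphi}(1+\abs{z}^2)^{-2}\,dz
\le\int\lvert\bar\partial\chi\rvert^2e^{-\varphi}\,dz<\infty.
\end{equation*}
Near a common zero $a$, the function $f$ is holomorphic and
$e^{-\varphi}\ge c\abs{z-a}^{-2n}$, so $f(a)=0$.  Thus the entire function
$G=\chi-f$ has the required values.  Since
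$\varphi\le\pi n\sigma\abs{z}^2+C$, it belongs to $\F_\eps$.
\end{proof}

\section{The sliding argument}\label{S:sliding}

The main step toward Theorem \ref{T:fock} is the following passage from
nonuniqueness to interpolation.

\begin{prop}\label{P:sliding}
Suppose that no complex subspace is resonant.  Let $W\subseteq\RR^m$ be
compact, $\eta>0$ and $\alpha<\beta$.  If there is a nonzero $F\in\F_\alpha$
with $j_\lambda F\in I$ for all $\lambda\in\Lambda(W+B_\eta)$, then
$(\Lambda(W),I)$ is interpolating for $\F_\beta$.
\end{prop}

We will slide the window until $F$ first violates one of the conditions.  The
violations occur on a null set, and Proposition \ref{P:multiplier} removes all
of them but one.  This frees one condition on a small open part of the window,
and the process can be repeated.  Obtaining independent functions from
translates which protrude slightly from a set is an idea of Amrein and
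Berthier \cite{AB}.  Removing the conditions at a multiple point a few at a
time is familiar from the m\'ethode d'Horace \cite{AH}.

Fix $W$, $I$ and $\beta$, and let
$\Gamma_0=\{\gamma\in\Gamma : \gamma_2\in W+B_1\}$.

\begin{defn}
A {\em profile} is a map $J$ from $\RR^m$ to the ideals of $A$ containing $I$,
such that $J(w)=A$ for $w\notin W$, and such that every $w$ has a neighborhood
on which $J\supseteq J(w)$.  For $0<r\le1$, put
\begin{equation*}
J^r(x)=\bigcap_{\abs{w-x}\le r}J(w).
\end{equation*}
The profile $J$ is {\em solvable with radius $r$} if for every
$c\in\ell^2(\Gamma_0,A)$ there is $H\in\F_\beta$ such that
\begin{equation*}
c_\gamma-j^\beta_{\gamma_1}H\in J^r(\gamma_2),\qquad\gamma\in\Gamma_0.
\end{equation*}
It is {\em solvable} if this holds for some $r$, and hence for all smaller
$r$.
\end{defn}

We order the profiles by pointwise inclusion.

\begin{lem}\label{L:chain}
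Let $\mathcal C$ be a nonempty chain of profiles, let $J$ be its pointwise
union, and let $0<r\le1$.  Then $J$ is a profile.  Moreover, there are
$J_*\in\mathcal C$, $r_*\in(0,r]$ and a finite set $\Sigma\subseteq\RR^m$ such
that for each $x\in W+B_1$ there is $w\in\Sigma$ with
\begin{equation*}
\abs{w-x}\le r\qquad\text{and}\qquad J(w)\subseteq J_*^{r_*}(x).
\end{equation*}
In particular, if $J$ is solvable then so is some member of $\mathcal C$.
\end{lem}

\begin{proof}
Since $A$ is finite dimensional, for each $w$ there is $J_w\in\mathcal C$ with
$J_w(w)=J(w)$.  Choose $r_w\in(0,r]$ such that $J_w\supseteq J(w)$ on
$w+B_{2r_w}$.  This shows that $J$ is a profile.  Cover $W+B_1$ by finitely
many of the balls $w+B_{r_w}$.  Let $\Sigma$ be the set of their centers, $J_*$
the largest of the corresponding $J_w$, and $r_*$ the smallest of the
corresponding $r_w$.  The last assertion holds because
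$J^r(x)\subseteq J(w)\subseteq J_*^{r_*}(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sliding}]
The map which equals $I$ on $W$ and $A$ elsewhere is a profile, so it is
enough to show that every profile is solvable.  Suppose not.  By Lemma
\ref{L:chain} and Zorn's lemma, there is a maximal unsolvable profile $J$.  It
is not identically $A$.

For $w\in\RR^m$, the ideal generated by
$\{j_{\gamma_1}F : \gamma\in\Gamma,\ \abs{\gamma_2-w}<t\}$ is the same for all
small $t>0$.  Call it $M(w)$.  Then $M\subseteq M(w)$ on a neighborhood of
$w$, and $j_{\gamma_1}F\in M(\gamma_2)$ for all $\gamma\in\Gamma$.  By
hypothesis, $M\subseteq I$ on $W$.  By Corollary \ref{C:uniqueness}, some
$j_{\gamma_1}F$ is a unit, so $M$ takes the value $A$.  It follows that
\begin{equation*}
Z=\{(w,h)\in\RR^m\times\RR^m : M(w+h)\not\subseteq J(w)\}
\end{equation*}
is a nonempty closed subset of $W\times(\RR^m\setminus\{0\})$, and it is
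closed in $\RR^m\times\RR^m$ as well.  Choose $(w_0,h)\in Z$ with $\abs{h}$
minimal, and consider the compact set
\begin{equation*}
N=\{w : (w,h)\in Z\}.
\end{equation*}

We claim that $\abs{N}=0$.  The sets $\{\dim J\ge d\}$ are open, and $J$ is
locally constant on each set $\{\dim J=d\}$.  So $N$ is a countable union of
Borel sets on which $J$ is constant.  If $w$ and $w'$ lie in one of these,
then $(w',h+w-w')\in Z$.  If that set had positive measure, then by Steinhaus'
theorem we could take $w-w'=-th$ with $0<t<1$, contrary to the choice of $h$.
This proves the claim.

Choose $\eps>0$ with $\alpha+s\eps<\beta$.  By Proposition \ref{P:multiplier},
there are $\rho>0$ and $G\in\F_\eps$ such that $G(0)=1$ and $G$ vanishes on
$\Lambda(N-w_0+B_\rho)\setminus\{0\}$.  There is a positive
$r\le\min(1,\rho/2)$ such that
\begin{equation}\label{E:away}
M(x')\subseteq J^r(x)\quad\text{if}\quad
\dist(x,N)\ge\rho/2\ \text{ and }\ \abs{x'-x-h}\le2r.
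\end{equation}
For otherwise a sequence of points of $Z$ would converge to a point $(x,h)$
with $\dist(x,N)\ge\rho/2$.  Since $(w_0,h)\in Z$, there is $\theta\in\Gamma$
with $\abs{\theta_2-w_0-h}<r$ and $j_{\theta_1}F\notin J(w_0)$.  Put
\begin{equation*}
\Phi=G^s\cdot T^\alpha_{-\theta_1}F,\qquad a=j_0\Phi.
\end{equation*}
As $G(0)=1$, we have $a\notin J(w_0)$.

Let $\Gamma_1=\{\mu\in\Gamma : \abs{\mu_2-w_0}\le r\}\subseteq\Gamma_0$.  For
$\mu\in\Gamma_1$ and $P\in A$, let $\Phi_{\mu,P}=T^\beta_{\mu_1}(P\Phi)$.  We
claim that
\begin{equation}\label{E:lagrange}
j^\beta_{\mu_1}\Phi_{\mu,P}=Pa,\qquad
j^\beta_{\gamma_1}\Phi_{\mu,P}\in J^r(\gamma_2)
\quad\text{for }\gamma\in\Gamma\setminus\{\mu\}.
\end{equation}
The first relation is immediate.  The jet in the second is a multiple of
\begin{equation*}
(j_{\gamma_1-\mu_1}G)^s\cdot j_{\gamma_1-\mu_1+\theta_1}F.
\end{equation*}
If $\dist(\gamma_2,N)<\rho/2$, then $\gamma_2-\mu_2\in N-w_0+B_\rho$, so
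$G(\gamma_1-\mu_1)=0$, and the first factor is zero in $A$.  Otherwise, the
second factor belongs to $M(\gamma_2-\mu_2+\theta_2)$, which is contained in
$J^r(\gamma_2)$ by \eqref{E:away}.  This proves \eqref{E:lagrange}.

Define $\tilde J(w)=J(w)+Aa$ if $\abs{w-w_0}<r/2$, and $\tilde J(w)=J(w)$
otherwise.  This profile is strictly larger than $J$, so it is solvable with
some radius $r'\le r/2$.  Apply Lemma \ref{L:chain} to the chain $\{J\}$ and
the radius $r'$.  We obtain $r_*\le r'$ and points $w_\gamma$, for
$\gamma\in\Gamma_0$, which lie in a finite set and satisfy
\begin{equation*}
\abs{w_\gamma-\gamma_2}\le r',\qquad
J(w_\gamma)\subseteq J^{r_*}(\gamma_2).
\end{equation*}

Let $c\in\ell^2(\Gamma_0,A)$.  There is $H_0\in\F_\beta$ such that
\begin{equation*}
b_\gamma=c_\gamma-j^\beta_{\gamma_1}H_0
\in\tilde J^{r'}(\gamma_2)\subseteq\tilde J(w_\gamma),
\qquad\gamma\in\Gamma_0,
\end{equation*}
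and $b$ is square summable by \eqref{E:bessel}.  If $\gamma\notin\Gamma_1$,
then $\abs{w_\gamma-w_0}>r/2$, so $b_\gamma\in J(w_\gamma)$.  If
$\mu\in\Gamma_1$, then there is $P_\mu\in A$ with
$b_\mu-P_\mu a\in J(w_\mu)$.  Since only finitely many ideals $J(w_\mu)$
occur, we may choose $P_\mu$ so that $\abs{P_\mu}\le C\abs{b_\mu}$.  Put
\begin{equation*}
H=H_0+\sum_{\mu\in\Gamma_1}\Phi_{\mu,P_\mu}.
\end{equation*}
Because $\alpha+s\eps<\beta$, we have
\begin{equation*}
\abs{\Phi_{\mu,P}(z)}e^{-\pi\beta\abs{z}^2/2}
\le C\abs{P}e^{-c'\abs{z-\mu_1}^2}
\end{equation*}
for some $c'>0$.  The points $\mu_1$ are separated, so the series converges in
$\F_\beta$.  By \eqref{E:lagrange} and the inclusion $J^r\subseteq J^{r_*}$, we
have $c_\gamma-j^\beta_{\gamma_1}H\in J^{r_*}(\gamma_2)$ for all
$\gamma\in\Gamma_0$.  So $J$ is solvable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fock}]
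Assume (a), and suppose that $qD(W^\circ)>\alpha^n$.  Choose a compact set $K$,
$\eta>0$ and $\beta>\alpha$ such that $K+B_{2\eta}\subseteq W$ and
$qD(K^\circ)>\beta^n$.  If $(\Lambda(W),I)$ were not sampling for $\F_\alpha$,
then Lemma \ref{L:limits} would give a nonzero $F\in\F_{(\alpha+\beta)/2}$
with $j_\lambda F\in I$ for all $\lambda\in\Lambda(K+B_\eta)$.  By Proposition
\ref{P:sliding}, $(\Lambda(K),I)$ would be interpolating for $\F_\beta$.  This
contradicts Lemma \ref{L:necessary} and \eqref{E:density}.

Next suppose that $qD(\overline W)<\alpha^n$.  Choose $\eta>0$ and
$\sigma<\alpha$ such that $qD(\overline W+B_{2\eta})<\sigma^n$.  By Lemma
\ref{L:necessary} and \eqref{E:density}, $(\Lambda(\overline W+B_{2\eta}),I)$
is not sampling for $\F_\sigma$.  By Lemma \ref{L:limits}, there is a nonzero
$F\in\F_{(\sigma+\alpha)/2}$ with $j_\lambda F\in I$ for all
$\lambda\in\Lambda(\overline W+B_\eta)$.  By Proposition \ref{P:sliding},
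$(\Lambda(W),I)$ is interpolating for $\F_\alpha$.  Thus (b) holds.

Conversely, assume (b), and suppose that $E\times U$ is rational, where $E$ is
a complex subspace of dimension $k$, and $0<k<n$.  Let $W=W_1\times W_2$,
where $W_1$ and $W_2$ are balls in $U$ and $U^\perp$.  Let $p$ be the
orthogonal projection of $\CC^n$ onto $E^\perp$, and let $X=p(\Lambda(W))$.
The image of $\Gamma$ in $E^\perp\times U^\perp$ is a lattice, so $X$ is
contained in a separated set which does not depend on $W_1$.  If $F$ belongs
to the Fock space $\F_\alpha(E^\perp)$, then $\norm{F\circ p}=\norm{F}$, and
since $\Lambda(W)$ is separated,
\begin{equation*}
\sum_{\lambda\in\Lambda(W)}\abs{F(p\lambda)}^2e^{-\pi\alpha\abs{\lambda}^2}
\le C\sum_{x\in X}\abs{F(x)}^2e^{-\pi\alpha\abs{x}^2}.
\end{equation*}
By (b), with $I$ the maximal ideal, $X$ is sampling for $\F_\alpha(E^\perp)$
whenever $\alpha^n<D(W)$.  By Lemma \ref{L:necessary}, applied in $E^\perp$,
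\begin{equation}\label{E:quotient}
\underline d(X)\ge D(W)^{1-k/n}.
\end{equation}
If $U\ne0$, then \eqref{E:quotient} fails when $W_2$ is fixed and $W_1$ is
large.  If $U=0$, then $\Lambda(W)$ is invariant under a fixed lattice in $E$,
so $D(W)\ge c\,\underline d(X)$ with $c>0$ independent of $W$, and
\eqref{E:quotient} fails when $W$ is small.  Hence no complex subspace is
resonant.
\end{proof}

\end{document}
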